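\documentclass[12pt,leqno]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem{examples}[example]{Examples}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cod}{\mathscr U}
\newcommand{\qle}{\mathscr E}
\newcommand{\uk}{\boldsymbol u}
\newcommand{\del}{\partial}
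\newcommand{\tE}{\widetilde E}
\DeclareMathOperator*{\Res}{Res}
\begin{document}
\title{Hydrodynamic integrability via Lie algebroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
This paper classifies the hydrodynamically integrable quasilinear systems in a
class which contains every evolutionary system in $2+1$ dimensions whose symbol
is generically diagonalizable and whose dispersion relation has no linear
factor. The characteristic curve may be singular and reducible, with components
of any genus and multiplicity. Integrable systems correspond bijectively to Lie
algebroids on projective curves, equipped with a rank one module and finite
dimensional linear data. All their local holomorphic solutions are then obtained
from a nonlinear Riemann--Hilbert problem.
\end{abstract}
\maketitle

\section{Introduction}

Consider a system of $k$ equations for $m$ functions of $n\geq3$ variables,
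\begin{equation}\label{eq:qls}
A_1(\uk)\del_{t_1}\uk+\cdots+A_n(\uk)\del_{t_n}\uk=0,
\end{equation}
with symbol $\sigma(u,\kappa)=\sum_j\kappa_jA_j(u)$. Ferapontov and
Khusnutdinova~\cite{FK} call it integrable if its simple waves can be superposed
in any number. A superposition of $N$ waves, or \emph{$N$-component hydrodynamic
reduction}, consists of a map $U$ and characteristic covectors
$\kappa_1,\ldots,\kappa_N$, depending on $N$ variables, such that
\begin{equation}\label{eq:red}
\sigma(U,\kappa_a)\,\del_aU=0,\qquad
\del_a\kappa_b\in\operatorname{span}\{\kappa_a,\kappa_b\}\quad\text{for }a\neq b.
\end{equation}
Tsarev's generalized hodograph method~\cite{Ts} turns reductions into solutions
of~\eqref{eq:qls} which depend on functions of one variable.

This test raises two basic questions. Which systems pass it? For multicomponent
systems in $2+1$ dimensions, this is the first problem posed at the end
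of~\cite{FK}. And does passing it give access to the general solution, which
depends on functions of two variables? The following example suggests where to
look for the answers.

\begin{example}\label{ex:chiral}
Let $J$ take values in a Lie group and $W$ in its Lie algebra $\mathfrak h$. The
system
\[
J^{-1}J_x=W_y,\qquad J^{-1}J_y=W_t
\]
is a first order form of a chiral model (cf.~\cite{Wa}). Its characteristic
covectors $\kappa=(\lambda^2,\lambda,1)$ form a conic, of multiplicity
$\dim\mathfrak h$. With $\xi_a=J^{-1}\del_aJ$, the equations~\eqref{eq:red} read
$\del_aW=\lambda_a\xi_a$ and $\del_a\lambda_b=0$, and cross differentiation
gives
\[
\del_a\xi_b=\frac{\lambda_a}{\lambda_b-\lambda_a}\,[\xi_a,\xi_b].
\]
Thus the interaction of two waves has a pole where their directions coincide.
The residue is a Lie bracket, and the consistency of three waves is its Jacobi
identity.
\end{example}

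I show that this mechanism accounts for all integrable systems which are
\emph{regular} in the sense of Definition~\ref{d:reg}. In particular,
$\uk_t=A(\uk)\uk_x+A'(\uk)\uk_y$ is regular near a general point whenever a
general linear combination of $A$ and $A'$ is diagonalizable and $\det\sigma$
has no linear factor. The residue makes the bundle of wave amplitudes, twisted
by the canonical bundle, into a Lie algebroid $\g$ on a partial normalization
$Y$ of the characteristic curve. This algebroid acts on the hyperplane bundle
$L$ through a differential operator $\delta\colon\g\otimes L\to L$. Together
with two linear maps between finite dimensional spaces, these objects form a
\emph{spectral datum} (Definition~\ref{d:datum}).

\begin{thm}\label{t:class}
Germs of regular hydrodynamically integrable systems, up to changes of the
dependent variables, correspond bijectively to spectral data, up to isomorphism.
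The codomain of the system is the local moduli space of regluings of $(Y,\g,L)$
by flows of $\g$. Its tangent space is $H^1(Y,\g)$, and the equation requires
$d\uk$ to lie in $H^1(Y,\g\otimes L^{-1})$.
\end{thm}

For the second result, cut $Y$ along a union of circles $\gamma$ into discs
$Y_+$ and an exterior $Y_-$, as in \S\ref{s:glue}. A \emph{hamiltonian} is a
holomorphic family $h_s$ ($0\leq s\leq1$) of fibre preserving maps from $L$ to
$\g\otimes L$, defined near the zero section over $\gamma$ and vanishing there
to second order. Its fibre derivative $h_s'$ takes values in $\g$.

\begin{thm}\label{t:RH}
Let a regular hydrodynamically integrable system be given near $u=0$. For any
hamiltonian, consider the following problem for sections $M_s$ of $L$ near
$\gamma$:
\begin{equation}\label{eq:RH}
\del_sM_s=\delta\bigl(h_s(M_s)\bigr),\qquad
M_0\text{ extends to }Y_+,\qquad M_1\text{ extends to }Y_-.
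\end{equation}
Its small solutions are canonically parametrized by a neighbourhood of zero in
$H^0(Y,L)$, and regluing by the flow of $h_s'(M_s)$ defines a solution $\uk$ of
the system. Every holomorphic germ of a solution with $\uk(0)=0$ arises in this
way.
\end{thm}

It follows from the first theorem and its proof that a regular integrable system
is determined by the $1$-jet of its coefficients at one point. Also, a regular
integrable evolutionary system whose characteristic curve is a smooth plane
curve of degree at least six is linear, whatever the multiplicity, and this
bound is sharp.

Earlier classifications concern two-component systems~\cite{FK2} and the classes
studied in~\cite{BFT,DFKN,FHK}. In all of these, the characteristic curve is a
conic of multiplicity one. Odesskii and Sokolov~\cite{OS} axiomatized the
Gibbons--Tsarev systems which govern reductions in multiplicity one, and built
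large families of examples. Odesskii~\cite{Od} constructed such systems on
moduli spaces of curves of every genus, and proved that Krichever's universal
Whitham hierarchy~\cite{Kr} passes the test. The identities in
Proposition~\ref{p:three} below extend his structure equations. (He also
associates to these equations a Lie algebroid of infinite rank, which is not the
one used here.) My starting point is the work of Calderbank~\cite{Ca}, who views
the characteristic and cocharacteristic varieties as two embeddings of one
variety, compares their line bundles, and so identifies the reductions of
compliant systems with nets. Here the cocharacteristic line bundle is replaced
by a sheaf of any rank, and integrability becomes an algebraic structure on its
Serre dual.

The regluing method is adapted from the Virasoro uniformization of moduli
spaces~\cite{BS,Ko}. Theorem~\ref{t:RH} is a nonlinear graviton construction in
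the sense of Penrose~\cite{Pe}. Such constructions are known for particular
equations with a given Lax pair, for instance in~\cite{MS,TT}, whereas here the
only input is the existence of reductions. I do not treat symbols with Jordan
blocks or linear factors, nor characteristic varieties of higher dimension. Thus
for $n>3$ the results concern hierarchies, rather than determined systems.

Section~\ref{s:qls} introduces regular systems, and Section~\ref{s:ag} spectral
data and their deformations. In Section~\ref{s:dg}, a spectral datum is
extracted from the interaction of waves. Theorems~\ref{t:class} and~\ref{t:RH}
are proved in Sections~\ref{s:hi} and~\ref{s:tw}.

All objects are holomorphic, and parameter spaces are shrunk without comment.
The symbol $\oint$ includes the factor $1/2\pi i$, and $K$ is the canonical
bundle of the smooth part of a curve, or of the fibres in a family of curves.

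\section{Quasilinear systems and their characteristic sheaves}\label{s:qls}

\subsection{Regular systems}

Let $\ft=\C^n$ be the space of independent variables, and $\cod$ a neighbourhood
of $0\in\C^m$. As in~\cite{Ca}, the system~\eqref{eq:qls} is identified with the
subbundle $\qle\leq\ft^*\otimes T\cod$, of codimension $k$, in which $d\uk$ must
lie. Two systems are \emph{equivalent} if they are related by a biholomorphism
of the germs $(\cod,0)$.

For $u\in\cod$ and $p=[\kappa]\in\PP(\ft^*)$, let
$E_p=\ker\sigma(u,\kappa)\leq T_u\cod$. The \emph{characteristic variety} $X_u$
is the reduced variety on which $E_p\neq0$, and $L$ is the restriction of
$\cO(1)$ to it. Thus $\tau\in\ft$ defines a section $\ell_\tau$ of $L$. The
\emph{characteristic sheaf} is
\[
\cF_u=\operatorname{coker}\bigl(\sigma^{\mathsf T}\colon
\cO(-1)^k\to T_u^*\cod\otimes\cO\bigr),
\]
and its fibre at $p$ is $E_p^*$. Let $X_u^\circ\subseteq X_u$ consist of the
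points near which $\bigcup_u\{u\}\times X_u$ is a manifold submersing onto
$\cod$, with $\dim E_p$ constant on it.

\begin{defn}\label{d:reg}
The system is \emph{regular} if, for all $u$ near $0$:
\begin{enumerate}
\item $X_u$ has pure dimension one and contains no line, and
$X_u\setminus X_u^\circ$ is finite;
\item $\cF_u$ is a torsion-free $\cO_{X_u}$-module;
\item $H^1(\cF_u\otimes L^{-1})=0$, and the natural maps
$T_u^*\cod\to H^0(\cF_u)$ and $\qle_u^*\to H^0(\cF_u\otimes L)$ are
isomorphisms.
\end{enumerate}
\end{defn}

The finiteness in (1) only excludes a nowhere dense analytic set of base points.

\begin{examples}
Suppose $n=3$, $k=m$ and $\det\sigma\not\equiv0$. Then $\sigma^{\mathsf T}$ is
an injective map of sheaves on $\PP^2$, so (3) holds and $\cF_u$ has no
subsheaf of finite support. Hence (2) holds if and only if, at a general point
of each component of $X_u$, $\dim E_p$ equals the multiplicity of that component
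in $\det\sigma$. This is the diagonalizability assumed in the introduction.

For $n=3$, the nondegenerate determined systems of types I, G and H in~\cite{Ca}
are also regular. They have $X_u\cong\PP^1$ and $L=\cO(2)$, with $\cF_u=\cO(2)$,
$\cO(3)$ and $\cO(4)$ respectively.
\end{examples}

\begin{lemma}\label{l:span}
Let $\qle$ be regular.
\begin{enumerate}
\item As $p=[\kappa]$ ranges over any cofinite subset of $X_u^\circ$, the spaces
$E_p$ span $T_u\cod$, and the spaces $\kappa\otimes E_p$ span $\qle_u$.
\item If $z$ is a local coordinate on $X_u^\circ$ and the columns of $Z(z)$ are
a frame of $E$, then the matrix $(Z,Z_z)$ is injective. Equivalently,
$T_u^*\cod$ spans the $1$-jets of $E^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
A section of a torsion-free sheaf which vanishes generically is zero, so (1)
follows from the definition. If $Za+Z_zb=0$, then
$\sigma(\kappa_z)Zb=-\sigma(\kappa)Z_zb=0$. Hence the symbol annihilates $Zb$
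along the whole tangent line. This line is not contained in $X_u$, so $b=0$ and
then $a=0$.
\end{proof}

\subsection{Hydrodynamic reductions}

A \emph{wave} at $u$ is a pair $(p,e)$ with $p\in X_u^\circ$ and $e\in E_p$,
usually written just $e$. Let $E^{(N)}$ be the manifold of $N$-tuples of waves
at a common point of $\cod$, with $p_1,\ldots,p_N$ distinct. The \emph{tangent
tuples} of a reduction~\eqref{eq:red} are given by $p_a=[\kappa_a]$ and
$e_a=\del_aU$. A \emph{simple wave} is a $1$-component reduction.

\begin{defn}
A regular system is \emph{hydrodynamically integrable} if for each $N$ there is
a dense open subset of $E^{(N)}$ with the following property: any $N$ simple
waves through a common point, whose tangents there form a tuple in this subset,
are the coordinate axes of an $N$-component reduction.
\end{defn}

This is the usual requirement that the Goursat problem for~\eqref{eq:red} be
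solvable~\cite{FK,OS}. In multiplicity one, it gives reductions depending on $N$
functions of one variable, up to reparametrization. It implies:
\begin{equation}\label{eq:T}
\text{tangent tuples of $3$-component reductions are dense in $E^{(3)}$.}
\end{equation}

\section{Algebraic geometry: spectral data}\label{s:ag}

\subsection{Lie algebroids on curves}

Let $Y$ be a reduced projective curve, not necessarily connected, with dualizing
sheaf $\omega_Y$. I use the following standard facts (see~\cite{AK}). The
functor $\cF\mapsto\cF^D=\mathcal Hom(\cF,\omega_Y)$ is an involution on
torsion-free coherent sheaves, and $H^i(\cF^D)=H^{1-i}(\cF)^*$. The stalk of
$\cF^D$ at $x$ consists of the meromorphic sections $\xi$ of $\cF^*\otimes K$
such that, for every $\alpha\in\cF_x$, the residues of $\alpha(\xi)$ on the
branches at $x$ sum to zero.

A \emph{cut} of $Y$ is a disjoint union $Y_+$ of closed discs in the smooth
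locus, at least one in each component. Write $\gamma=\del Y_+$, and $Y_-$ for
the closure of the complement. Sections over $Y_\pm$ or $\gamma$ are understood
to be holomorphic on some neighbourhood. These sets have arbitrarily small Stein
neighbourhoods, so they compute coherent cohomology.

A \emph{Lie algebroid} on $Y$ is here a torsion-free coherent sheaf $\g$ with a
Lie bracket and an $\cO_Y$-linear \emph{anchor}
$\rho\colon\g\to\operatorname{Der}\cO_Y$, such that
$[\xi,f\eta]=f[\xi,\eta]+(\rho(\xi)f)\eta$. A line bundle $L$ is a \emph{module}
if it is equipped with a $\C$-linear sheaf map $\delta\colon\g\otimes L\to L$
for which the operators $\cL_\xi\ell=\delta(\xi\otimes\ell)$ satisfy
\[
\cL_\xi(f\ell)=f\cL_\xi\ell+(\rho(\xi)f)\ell,\qquad
[\cL_\xi,\cL_\eta]=\cL_{[\xi,\eta]}.
\]
Up to sign, this is a right module in the sense of Rinehart~\cite{Ri}. I also
write $\cL_\xi$ for $\rho(\xi)$, for $[\xi,\cdot]$, and for the induced action
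on tensors. The operator $\delta$ extends to a complex
$\bigwedge^2\g\otimes L\to\g\otimes L\to L$ by
\begin{equation}\label{eq:d2}
\delta(\xi\wedge\eta\otimes\ell)=[\xi,\eta]\otimes\ell
+\eta\otimes\cL_\xi\ell-\xi\otimes\cL_\eta\ell,
\end{equation}
and this definition amounts to Cartan's formula
\begin{equation}\label{eq:cartan}
\cL_\xi\phi=\xi\otimes\delta\phi+\delta(\xi\wedge\phi),\qquad\phi\in\g\otimes L.
\end{equation}
Place $L$ in degree zero, and let $\HH$ be the hypercohomology of the complex in
degree zero. Given a cut, $\HH$ consists of classes $[\ell_-,\ell_+,\phi]$,
where $\ell_\pm$ are sections of $L$ over $Y_\pm$, $\phi$ is a section of
$\g\otimes L$ over $\gamma$, and $\ell_--\ell_+=\delta\phi$. The coboundaries
are the triples
\begin{equation}\label{eq:cob}
(\delta\psi_-,\ \delta\psi_+,\ \psi_--\psi_++\delta\chi),
\end{equation}
with $\psi_\pm$ defined over $Y_\pm$ and $\chi$ over $\gamma$. There is a
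natural map $H^0(L)\to\HH$, $\ell\mapsto[\ell,\ell,0]$.

\begin{defn}\label{d:datum}
A \emph{spectral datum} consists of a reduced projective curve $Y$, a Lie
algebroid $\g$, a module $(L,\delta)$, and linear maps $\ft\to H^0(L)$ and
$\varpi\colon\HH\to H^0(L)$, such that:
\begin{enumerate}
\item $\ft$ has no base points and maps $Y$ birationally onto a curve in
$\PP(\ft^*)$ containing no line;
\item $H^0(\g\otimes L)=0$, and $\delta$ induces the zero map
$H^1(\g\otimes L)\to H^1(L)$;
\item $\varpi$ is a left inverse of $H^0(L)\to\HH$;
\item every germ of a meromorphic function which preserves $\g$ lies in $\cO_Y$.
\end{enumerate}
\end{defn}

Condition (4) merely selects $Y$ among the partial normalizations of its image.
If $H^1(\g\otimes L)=0$, then $H^0(L)\to\HH$ is onto, so $\varpi$ is unique when
it exists. This will be the case for evolutionary systems.

\begin{examples}\label{ex:data}
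Let $Y$ be smooth and connected, and $\ft$ any linear system satisfying (1).

(a) Take $\g=K^{-1}(-D)$, $L=K(D')$ and $\delta=d$, for divisors $0\leq D'<D$.
Then $\HH$ is a space of abelian differentials of the second kind modulo exact
ones, and $\varpi$ is a normalization of periods. These are the ingredients of
Whitham theory~\cite{Kr,Od}.

(b) Take $\g=\operatorname{ad}(P)(-D)$ and $\delta=0$, where $P$ is a principal
bundle and $D$ is a large effective divisor. The complex has $L$ as a direct
summand, so $\varpi$ exists. Example~\ref{ex:chiral} has
$\g=\mathfrak h\otimes\cO_{\PP^1}(-3)$.

(c) Take $\g=\operatorname{At}(P)(-D)$, where $\operatorname{At}(P)$ is the
Atiyah algebroid, with $L=K(D')$, $\delta=d\circ\rho$ and $D$ large. The anchor
maps this complex to the one in (a), so $\varpi$ can be pulled back. By
Theorem~\ref{t:class}, this gives a nonabelian Whitham system for every genus
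and every structure group.
\end{examples}

\subsection{Regluing}\label{s:glue}

Fix a spectral datum. Centre the discs of the cut at the zeros of a general
$\tau_-\in\ft$, and make them so small that some $\tau_+\in\ft$ has no zero on
them. Thus $\ell_{\tau_\pm}$ is nowhere zero on $Y_\pm$.

A \emph{gluing} over a germ of a manifold $(S,0)$ is a section $\xi_s$ of $\g$
over $\gamma$ which depends holomorphically on $s$ near $[0,1]$ and on a point
of $S$, and vanishes at $0\in S$. Its flow $g_s$ is defined by
$\del_sg_s=\cL_{\xi_s}g_s$ and $g_0=1$. It acts near $\gamma$ by automorphisms
of $(\cO_Y,\g,L,\delta)$. Gluing $Y_+$ to $Y_-$ by $g=g_1$ gives a family
$(Y_g,\g_g,L_g)$ over $S$. For example, sections of $L_g$ are pairs $\ell_\pm$
with $\ell_-=g\ell_+$.

For $v\in TS$, define $\zeta_{v,s}$ by
$\del_s\zeta_{v,s}=\del_v\xi_s+[\xi_s,\zeta_{v,s}]$ and $\zeta_{v,0}=0$. Then
$\del_vg_s=\cL_{\zeta_{v,s}}g_s$, and
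\begin{equation}\label{eq:zeta}
\zeta_v:=\zeta_{v,1}=\int_0^1g_1g_s^{-1}\del_v\xi_s\,ds.
\end{equation}
For commuting $v,w$, the quantity
$R=\del_v\zeta_{w,s}-\del_w\zeta_{v,s}-[\zeta_{v,s},\zeta_{w,s}]$ satisfies
$\del_sR=[\xi_s,R]$, and so vanishes. Hence the product Lie algebroids
$TS\times\g$ over $S\times Y_\pm$ glue to a Lie algebroid $\hg$ on the total
space of the family. A \emph{lift} of $v$ to $\hg$ is a pair $v+\eta_\pm$ with
\begin{equation}\label{eq:lift}
\eta_-+\zeta_v=g\eta_+,
\end{equation}
and it acts on functions, $\g_g$ and $L_g$ by $\del_v+\cL_{\eta_\pm}$. The
obstruction to a global holomorphic lift is the \emph{Kodaira--Spencer class}
$[\zeta_v]\in H^1(\g_g)$. By semicontinuity $H^0(\g_g\otimes L_g)=0$, and also
$H^0(\g_g)=0$, since $\g$ embeds in $\g\otimes L$. So lifts are unique, and the
spaces $H^1(\g_g)$ form a vector bundle.

Sections of $\hg$ have local flows even at singular points, as one sees by
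extending the derivations to an ambient manifold and a free presentation.
\emph{Isomorphisms} of families are required to preserve $\hg$ and its action,
and to be the identity over $0\in S$.

\begin{lemma}\label{l:var}
Put $I\ell=\int_0^1\xi_s\otimes g_s\ell\,ds$.
\begin{enumerate}
\item The spaces $H^0(L_g)$ form a vector bundle, which is trivialized by
$\varpi_g(\ell)=\varpi[\ell_-,\ell_+,I\ell_+]\in H^0(L)$.
\item Let $\ell$ be a section of this bundle with $\varpi_g\ell$ constant. If
$v+\eta_\pm$ is a meromorphic lift of a tangent vector along one fibre, and
$\psi_\pm=\eta_\pm\otimes\ell_\pm$ are holomorphic, then this lift annihilates
$\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\omega\in H^0(\omega_Y\otimes L^{-1})$. By duality and
Definition~\ref{d:datum}(2),
\begin{equation}\label{eq:omega}
\oint_\gamma\omega\,\delta\phi=0\qquad\text{for all sections $\phi$ of
$\g\otimes L$ over $\gamma$.}
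\end{equation}
Taking $\phi=\xi\otimes\ell$ and integrating by parts gives $\cL_\xi\omega=0$.
Thus $g\omega=\omega$, so $\omega$ persists on $Y_g$. By semicontinuity
$h^1(L_g)$ is constant, and hence so is $h^0(L_g)$. Since $\delta I=g-1$, the
map $\varpi_g$ is well defined. It is the identity at $0\in S$.

(2) Write $\equiv$ for equality modulo $\delta(\bigwedge^2\g\otimes L)$. For a
fixed section $\ell_0$, formula~\eqref{eq:d2} gives
$\del_v(\xi_s\otimes g_s\ell_0)\equiv\del_s(\zeta_{v,s}\otimes g_s\ell_0)$.
Differentiating $\varpi_g\ell$ therefore yields
\begin{equation}\label{eq:var}
\varpi\bigl[\del_v\ell_-,\ \del_v\ell_+,\
I\del_v\ell_++\zeta_v\otimes\ell_-\bigr]=0.
\end{equation}
The derivative of $\ell$ along the lift is the holomorphic section
$\del_v\ell_\pm+\delta\psi_\pm$. By~\eqref{eq:cartan} and~\eqref{eq:lift},
\[
I\delta\psi_+\equiv g\psi_+-\psi_+=\psi_--\psi_++\zeta_v\otimes\ell_-.
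\]
So the cocycle of this section differs from the one in~\eqref{eq:var} by a
coboundary. It thus lies in the kernel of $\varpi_g$, which is zero.
\end{proof}

In any family, I write $\ell_\tau$ for the section which $\varpi_g$ sends to the
image of $\tau\in\ft$. Now choose sections $\xi^1,\ldots,\xi^m$ of $\g$ over
$\gamma$ which represent a basis of $H^1(\g)$. The \emph{model family} is
defined by the gluing $\sum_iu_i\xi^i$ over $\cod=(\C^m,0)$. Its
Kodaira--Spencer map is an isomorphism.

\begin{lemma}\label{l:univ}
The family of any gluing over $S$ is isomorphic to the pullback of the model
family by a map $u\colon(S,0)\to(\cod,0)$. Both the map and the isomorphism are
unique, and the isomorphism preserves $\varpi_g$.
\end{lemma}
\begin{proof}
Consider the gluing $\xi_s+\sum_iu_i\xi^i$ over $S\times\cod$. The kernel of its
Kodaira--Spencer map is a distribution complementary to $T\cod$, whose sections
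have unique global lifts. A bracket of lifts is a lift, so the distribution is
integrable and the lifts define a flat connection along its leaves. Project
$S\times0$ along the leaves to $0\times\cod$. Parallel transport gives the
required isomorphism, and it preserves $\varpi_g$ by Lemma~\ref{l:var}(2).

For uniqueness, let $\Theta$ be an isomorphism between the pullbacks by $u$ and
$u'$, and restrict to a line in $S$ with coordinate $y$. In the product charts,
$\Theta$ sends $\del_y$ to $\del_y+\eta_\pm$. Suppose that $\eta_\pm$ and
$\del_y(u-u')$ are $O(y^j)$, as is true for $j=0$. Then $\Theta-1$ and $u-u'$
are $O(y^{j+1})$, and compatibility with~\eqref{eq:lift} gives
\[
\eta_--\eta_+=\textstyle\sum_i\del_y(u_i-u_i')\,\xi^i+O(y^{j+1}).
\]
The $\xi^i$ are independent in $H^1(\g)$, and $H^0(\g)=0$, so the coefficients
of $y^j$ all vanish. By induction, $u=u'$ and $\Theta=1$.
\end{proof}

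\section{Differential geometry: interacting waves}\label{s:dg}

Throughout this section, $\qle$ is a regular system satisfying~\eqref{eq:T}.

\subsection{Two and three waves}

Consider a point of a reduction at which the tangent tuple lies in $E^{(N)}$ and
the vectors $e_a$ are nonzero. Put $\Gamma_{ab}=\del_a\del_bU$, and define
$B_{ab}$ by $\del_a\kappa_b=B_{ab}\kappa_a$ modulo $\kappa_b$. Differentiating
$\sigma(\kappa_b)e_b=0$ gives
\[
\sigma(\kappa_b)\Gamma_{ab}+B_{ab}\,\sigma(\kappa_a)e_b
+(\del_{e_a}\sigma)(\kappa_b)e_b=0.
\]
Multiply by $\lambda$ and add the equation with $a,b$ exchanged. The result is
\begin{equation}\label{eq:pencil}
\sigma(\kappa_a+\lambda\kappa_b)
\bigl(\lambda^{-1}B_{ba}e_a+\Gamma_{ab}+\lambda B_{ab}e_b\bigr)
=-(\del_{e_b}\sigma)(\kappa_a)e_a-\lambda(\del_{e_a}\sigma)(\kappa_b)e_b.
\end{equation}
For \emph{any} two distinct points of $X_u$, singular or not, the matrix on the
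left is injective for all but finitely many $\lambda$, because $X_u$ contains no
line. Apply holomorphic left inverses at three such nonzero values of $\lambda$,
and interpolate. This proves the following.

\begin{itemize}
\item[$(*)$] Near any pair of distinct points of $X_u$, the vectors
$\Gamma_{ab}$ and $B_{ab}e_b$ are the values at $(e_a,e_b)$ of bilinear maps
$\C^m\times\C^m\to\C^m$. These maps are holomorphic in
$(u,\kappa_a,\kappa_b)$ on an open subset of $\cod\times\ft^*\times\ft^*$, and
depend only on the $1$-jet of $\sigma$ at $u$.
\end{itemize}

By~\eqref{eq:T} and continuity, these local formulae agree on $E^{(2)}$, and the
second is everywhere proportional to $e_b$. A linear map for which every vector
is an eigenvector is a scalar. Hence there are holomorphic functions on
$E^{(2)}$,
\[
\Gamma_{ab}=\Gamma(e_a,e_b)\in\C^m,\qquad
B_{ab}=B(e_a,p_b)\in\operatorname{Hom}(L_{p_a},L_{p_b}),
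\]
with $\Gamma$ symmetric and bilinear, and $B$ linear in $e_a$.

Let $\tE$ be the manifold of triples $(u,\kappa,e)$ such that $([\kappa],e)$ is
a wave at $u$. A wave $e_a$ at $u$ defines a vector field $D_a=D_{e_a}$ along
the fibre $\tE_u$, away from $p_a$, by
\begin{equation}\label{eq:D}
D_a(u,\kappa_b,e_b)=(e_a,\ B_{ab}\kappa_a,\ \Gamma_{ab}).
\end{equation}
Up to rescaling $\kappa_b$, this is the derivative $\del_a$ along a reduction.
By density, $D_a$ is tangent to $\tE$ and independent of the coordinates on
$\cod$. It differentiates sections of $L$ and $E^*$, which are functions on
$\tE$. It also differentiates functions of several waves other than the $a$th.

Regard $\alpha\in T_u^*\cod$ as a constant $1$-form, and so as a section of
$E^*$. Then $(*)$ has two consequences, valid at singular points too.
\begin{itemize}
\item[(R1)] At a fixed point of $\tE_u$ over $q$, the components of $D_e$, as
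functions of $e$, are sections of $\cF_u$ on $X_u\setminus\{q\}$. Likewise
$B(\cdot,q)$ is a section of $\cF_u\otimes L^{-1}$ there, with values in $L_q$.
\item[(R2)] For a wave $(p,e)$, the derivatives $D_e\alpha$ and
$(D_e\ell_\tau)\,\alpha$ are sections of $\cF_u$ and $\cF_u\otimes L$ on
$X_u\setminus\{p\}$, depending holomorphically on $(p,e)$.
\end{itemize}

\begin{prop}\label{p:three}
For any function $F$ of $(u,\kappa_c,e_c)$,
\begin{equation}\label{eq:flat}
D_aD_bF=D_bD_aF,\qquad\text{and}\qquad D_aB_{bc}=B_{ba}B_{ac}.
\end{equation}
\end{prop}
\begin{proof}
If $F$ is invariant under scaling $\kappa_c$, the first identity is the symmetry
of $\del_a\del_bF$ along reductions, and it holds everywhere by~\eqref{eq:T}.
Hence the derivation $D_aD_b-D_bD_a$ sends $\kappa_c$ to a multiple of itself.
By~\eqref{eq:D}, it sends $\kappa_c$ to
\[
(D_aB_{bc}-B_{ba}B_{ac})\kappa_b-(D_bB_{ac}-B_{ab}B_{bc})\kappa_a.
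\]
A line meets $X_u$ in a finite set, so $\kappa_a,\kappa_b,\kappa_c$ are
generically independent. All three coefficients therefore vanish.
\end{proof}

\begin{lemma}\label{l:pole}
$B$ and $\Gamma$ have at most double poles on the diagonal of
$X_u^\circ\times X_u^\circ$.
\end{lemma}
\begin{proof}
It suffices to work near a general point of the diagonal. Choose a local
parametrization $\kappa(u,z)$ with $\kappa,\kappa_z,\kappa_{zz}$ independent,
and a frame $Z(u,z)$ of $E$. Let $e=Z(z)a$ and $e'=Z(w)b$, and let $f=D_ew$.
Tangency of $D_e$ to $\tE$ means that, for some vector $c$,
\begin{equation}\label{eq:tang}
\begin{split}
B(e,w)\,\kappa(z)&=\del_e\kappa(w)+f\kappa_z(w)\mod\kappa(w),\\
\Gamma(e,e')&=\del_eZ(w)b+fZ_z(w)b+Z(w)c.
\end{split}
\end{equation}
Expanding $\kappa(z)$ about $w$ shows that $(z-w)^2B$ and $(z-w)f$ are bounded.
Exchange $e$ and $e'$ in the second equation, with $\tilde c$ in place of $c$,
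and subtract. This gives $Z(w)c-Z(z)\tilde c=O(|z-w|^{-1})$. By
Lemma~\ref{l:span}(2), $c$ and $\tilde c$ are $O(|z-w|^{-2})$.
\end{proof}

\subsection{Residues}

Now put $u=0$ and drop it from the notation. Let $\g=\cF^D$, so that
$\g=E\otimes K$ on $X^\circ$. Let $Y\to X$ be the partial normalization whose
functions are the meromorphic functions preserving $\cF$, or equivalently $\g$.
Both sheaves are then $\cO_Y$-modules, and I write $L$ also for its pullback to
$Y$. For local sections $\xi$ of $\g$ and $\phi$ of $\g\otimes L$ on $X^\circ$,
define
\begin{equation}\label{eq:res}
\cL_\xi\big|_q=\Res_{p=q}D_{\xi(p)},\qquad
(\delta\phi)(q)=\Res_{p=q}B(\phi(p),q).
\end{equation}
The $\cod$-component of $D_{\xi(p)}$ has no pole, so $\cL_\xi$ is a vector field
tangent to $\tE_0$. It acts on $L$ and $E$, covers a vector field $\rho(\xi)$ on
$X^\circ$, and hence acts on $K$ and $\g$. Put $[\xi,\eta]=\cL_\xi\eta$.

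Choose a cut with discs in $X^\circ$. For a section $\phi$ of $\g\otimes L$ over
$\gamma$, and $q$ in the interior of $Y_\pm$, put
$(B_\pm\phi)(q)=\oint_\gamma B(\phi(p),q)$. By (R2), these are sections of $L$
on $Y_\pm$. Moving the contour continues them across $\gamma$, and shows that
\begin{equation}\label{eq:jump}
B_+\phi-B_-\phi=\delta\phi.
\end{equation}

\begin{prop}\label{p:datum}
These operations, with
\begin{equation}\label{eq:varpi}
\varpi[\ell_-,\ell_+,\phi]=\ell_\pm+B_\pm\phi\quad\text{on }Y_\pm,
\end{equation}
define a spectral datum, depending only on the equivalence class of $\qle$.
\end{prop}
\begin{proof}
I use repeatedly that a Lie derivative of a $1$-form has zero integral around a
circle. Also, for a bidifferential on an annulus with poles only on the
diagonal,
\begin{equation}\label{eq:swap}
\oint_q\Res_{p=q}=-\oint_p\Res_{q=p}.
\end{equation}
Indeed each side is the integral over a torus with $|p|>|q|$, minus the integral
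over one with $|p|<|q|$.

\emph{The anchor.} By Lemma~\ref{l:pole}, $\delta$ has order at most one, and
$\cL_\xi$ depends only on the $1$-jet of $\xi$. By~\eqref{eq:D}, the identity
$\cL_\xi\ell=\delta(\xi\otimes\ell)$ holds for $\ell=\ell_\tau$. These sections
span the $1$-jets of $L$ on $X^\circ$, so it holds for all $\ell$. Thus $\rho$
is the symbol of $\delta$, and is $\cO$-linear.

\emph{Skew symmetry.} For $\xi,\eta$ on an annulus and $\alpha\in T_0^*\cod$,
\[
-\oint\alpha(\cL_\xi\eta)=\oint(\cL_\xi\alpha)(\eta)
=\oint_q\Res_{p=q}\alpha\bigl(\Gamma(\xi(p),\eta(q))\bigr).
\]
This is skew in $\xi,\eta$ by~\eqref{eq:swap}. So the adjoint of the first order
operator $\eta\mapsto\cL_\xi\eta+\cL_\eta\xi$ annihilates every $\alpha$. By
Lemma~\ref{l:span}(2), the operator is zero.

\emph{The Jacobi identity.} In the first equation of~\eqref{eq:flat}, put
$e_a=\xi(p_a)$ and $e_b=\eta(p_b)$, with $\xi,\eta$ holomorphic on a disc about
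$p_c$. Integrate $p_b$ around $p_c$, and $p_a$ around a larger circle. In
$D_bD_aF$, the integral of $D_b$ acts as $\cL_\eta$ on the variable $c$ and as
zero on the variable $a$, so the result is $\cL_\eta\cL_\xi F$. In $D_aD_bF$,
the integral of $D_a$ acts as $\cL_\xi$ on both $b$ and $c$. Integration by
parts in $b$ then gives $\cL_\xi\cL_\eta F-\cL_{[\xi,\eta]}F$. Thus
$[\cL_\xi,\cL_\eta]=\cL_{[\xi,\eta]}$ on $\tE_0$, which proves both the Jacobi
identity and the module property.

\emph{Extension to $Y$.} Let $\xi$ be a section of $\g$ over $Y_-$; such
sections generate $\g$ there. By (R1) and the residue theorem,
$\cL_\xi=-\oint_\gamma D_{\xi(p)}$ in the interior of $Y_-$. Hence, by (R2),
$\cL_\xi\alpha$ is a section of $\cF$, and $\cL_\xi\ell_\tau$ is a section of
$L$ on $Y$. Ratios of the $\ell_\tau$ are affine coordinates on $\PP(\ft^*)$, so
$\rho(\xi)\cO_X\subseteq\cO_Y$. Since the sections $\alpha$ generate $\cF$ over
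$\cO_X$, it follows that $\cL_\xi$ preserves $\cF$. It therefore preserves the
multiplier ring $\cO_Y$, the bundle $L$, and the annihilator $\g$ of $\cF$ under
the residue pairing. The Leibniz rules now extend $\rho$, the bracket and
$\delta$ to all local sections on $Y$.

\emph{The map $\varpi$.} By~\eqref{eq:jump}, $\delta$ is zero on $H^1$, and the
two expressions in~\eqref{eq:varpi} define a global section of $L$. I check that
this section vanishes on each kind of coboundary in~\eqref{eq:cob}. It suffices
to do so on either $Y_+$ or $Y_-$. The residue theorem and (R1) give
$B_+\psi_-=0$ and $B_-\psi_+=0$. Next, pair the second equation
of~\eqref{eq:flat} with $\xi(p_a)$ and $\phi(p_b)$, where $p_c$ is in the
interior of $Y_-$, and apply $\oint_{p_b\in\gamma}\Res_{p_a=p_b}$. The left side
gives $-B_-(\cL_\xi\phi)$. By~\eqref{eq:swap}, the right side gives
$-B_-(\xi\otimes\delta\phi)$. Hence $B_-\delta(\xi\wedge\phi)=0$
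by~\eqref{eq:cartan}, as required.

Thus $\varpi$ is defined on $\HH$, and it is clearly a left inverse of
$H^0(L)\to\HH$. It is unchanged when discs are shrunk or added, so it does not
depend on the cut. Finally $H^0(\g\otimes L)=H^1(\cF\otimes L^{-1})^*=0$, and
conditions (1) and (4) of Definition~\ref{d:datum} hold by construction.
\end{proof}

The datum determines $B$ at $u=0$. Indeed, for each $\phi$,
\begin{equation}\label{eq:recover}
(B_-\phi,\ B_+\phi,\ -\phi)\ \text{is the unique cocycle in $\ker\varpi$ with
last entry }-\phi,
\end{equation}
since two such cocycles differ by an element of $H^0(L)$. The integrals
$B_\pm\phi$ in turn determine their kernel $B$.

\section{Hydrodynamic integrability}\label{s:hi}

\subsection{Uniqueness}

\begin{prop}\label{p:unique}
Regular systems $\qle$ and $\qle'$ which satisfy~\eqref{eq:T} and have
isomorphic spectral data are equivalent.
\end{prop}
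\begin{proof}
Identify the tangent spaces at $0$ with $T=H^0(\cF)^*$ by a linear change of
coordinates. Then $\qle_0=\qle'_0$, and $B=B'$ at $u=0$ by~\eqref{eq:recover}. I
work over $X_0^\circ\cap X_0'^\circ$, where $\tE$ and $\tE'$ are locally graphs
$w=W(u,y)$ and $w=W'(u,y)$ in the same ambient coordinates $(u,y,w)$. Let $\fm$
be the ideal generated by the coordinates $u_i$. I claim that, for each
$j\geq1$, a change of coordinates on $\cod$ achieves
\begin{equation}\label{eq:ind}
W=W',\qquad B=B',\qquad\Gamma=\Gamma'\mod\fm^j.
\end{equation}
A change $u\mapsto u+Q(u)$, with $Q$ homogeneous of degree $j+2$, has the
following effect modulo $\fm^{j+1}$: it adds the second derivative of $Q$ to
$\Gamma$, and leaves $W$ and $B$ unaltered.

At $u=0$, the residues $\cL_\xi\alpha$ agree for the two systems, for all $\xi$
and $\alpha$. So $\Gamma-\Gamma'$ has no pole on the diagonal. By (R1), it is a
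global section of $\cF$ in each variable, and so lies in $S^2T^*\otimes T$. A
quadratic change removes it, proving~\eqref{eq:ind} for $j=1$.

Assume~\eqref{eq:ind}, so that $D=D'$ modulo $\fm^j$. Tangency to the graph
reads $\del_eW+W_yD_ey=D_ew$. Subtracting the two versions gives
$\del_e(W-W')\in\fm^j$. The vectors $e$ span $T$, so $W-W'\in\fm^{j+1}$. The
same argument, applied to $D_aB_{bc}=B_{ba}B_{ac}$, gives $B-B'\in\fm^{j+1}$.

Write the term of degree $j$ in $\Gamma-\Gamma'$ as $C(u,\ldots,u;e_b,e_c)$,
with $C$ symmetric and multilinear in its first $j$ arguments. The identity
$D_a\Gamma_{bc}=D_b\Gamma_{ac}$ gives
\[
C(e_a,u,\ldots,u;e_b,e_c)=C(e_b,u,\ldots,u;e_a,e_c).
\]
The left side is linear in $e_a\in T$, and the vectors $e_b$ span $T$. So in its
penultimate argument, $C$ is the restriction to waves of a linear function on
$T$. By the symmetry of $\Gamma$, the same is true of the last argument. The
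displayed identity now says that $C\in S^{j+2}T^*\otimes T$, and a change of
degree $j+2$ removes it. This proves the claim. The successive changes converge
to a formal map $\Psi$ which intertwines $\tE$ and $D$ with $\tE'$ and $D'$.

To see that $\Psi$ is analytic, choose $2m$ waves at $0$, with distinct
directions, forming two bases $(e_a)$ and $(\bar e_a)$ of $T$. For $c\in\C^m$,
define a vector field near this point of $E^{(2m)}$ by
\[
\dot u=\sum_ac_ae_a=\sum_a\bar c_a\bar e_a,\qquad
\dot{\bar e}_b=\sum_ac_aD_{e_a}\bar e_b,\qquad
\dot e_b=\sum_a\bar c_aD_{\bar e_a}e_b.
\]
Here bars are only labels, the first equation defines the $\bar c_a$, and the
others move the waves together with their directions. Flowing for unit time and
projecting to $\cod$ defines a local biholomorphism $c\mapsto\exp(c)$. Since
$\Psi\circ\exp=\exp'$ as formal series, $\Psi$ converges. It maps waves to
waves, and hence $\qle$ to $\qle'$ by Lemma~\ref{l:span}(1).
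\end{proof}

\subsection{Existence}

I use Darboux's third theorem on the Goursat problem~\cite{Da}. Consider a first
order system which expresses certain partial derivatives of each unknown as
functions of the unknowns, and whose cross derivative conditions hold
identically. Then each unknown may be prescribed on the coordinate subspace of
the remaining variables, and there is a unique local solution. A proof in all
dimensions is given in~\cite{BJK}, by a Picard iteration which applies equally
to holomorphic data on polydiscs.

\begin{prop}\label{p:exist}
Every spectral datum is the datum of a regular hydrodynamically integrable
system on the base $\cod$ of its model family.
\end{prop}
\begin{proof}
\emph{The system.} Write $(Y_u,\g_u,L_u)$ for the model family, and put
$\cF_u=\g_u^D$. Identify $T_u^*\cod$ with $H^0(\cF_u)$ by
$\alpha(v)=-\oint_\gamma\alpha(\zeta_v)$. The sections $\ell_\tau$ map $Y_u$
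birationally onto a curve $X_u\subseteq\PP(\ft^*)$ without lines, because this
is an open condition. Regard $\cF_u$ as a sheaf on $\PP(\ft^*)$. Since
$H^1(\cF_u(-1))=H^0(\g_u\otimes L_u)^*=0$, it is $0$-regular in the sense of
Castelnuovo and Mumford. Hence it is globally generated, the map
$\ft\otimes H^0(\cF_u)\to H^0(\cF_u(1))$ is onto, and the kernel of
$H^0(\cF_u)\otimes\cO\to\cF_u$, being $1$-regular, is generated by linear
relations. Therefore
\begin{equation}\label{eq:E}
\qle_u=H^0(\cF_u(1))^*=H^1(\g_u\otimes L_u^{-1})
\leq\ft^*\otimes H^1(\g_u)
\end{equation}
is a regular system with characteristic sheaf $\cF_u$. In particular
$E=\g_u\otimes K^{-1}$ on $X_u^\circ$.

\emph{Lifting waves.} Let $e=\xi\otimes\del_z$ be a wave at the point $p$ with
coordinate $z_0$. The Kodaira--Spencer map is bijective and $H^0(\g_u)=0$. So
there is a unique meromorphic lift $\hat e=v+\eta_\pm$ along $Y_u$ whose only
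pole is at $p$, with principal part $\xi/(z_0-z)$. The residue theorem
and~\eqref{eq:lift} give $\alpha(v)=\alpha(e)$ for all $\alpha$, that is, $v=e$.
Let $D_e$ be the action of $\hat e$ on the curves, on $E$ and on $L$.

If $\ell_\tau(p)=0$, then $D_e\ell_\tau=0$ by Lemma~\ref{l:var}(2). So
$D_e\ell_\tau$ depends on $\tau$ only through $\ell_\tau(p)$, which means that
\begin{equation}\label{eq:secant}
D_a\kappa_b=B_{ab}\kappa_a\qquad\text{for some function }B_{ab}.
\end{equation}

\emph{Compatibility.} Pull the family back to the manifold $E^{(2)}$ of pairs
$(e_a,e_b)$. Choose a local vector field $V_a$ on $E^{(2)}$ which moves
$(u,e_b)$ by $D_a$, and similarly $V_b$. The lifts $\hat e_a$ and $\hat e_b$
give meromorphic lifts $\hat V_a$ and $\hat V_b$ of these vector fields. Near
$p_b$, the lift $\hat V_a$ is holomorphic. By the choice of $V_a$, its flow
preserves the section $p_b$ and the principal part of $\hat V_b$ along it. So
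$[\hat V_a,\hat V_b]$ has no pole at $p_b$, and likewise none at $p_a$.

This bracket is thus a global holomorphic lift of $[V_a,V_b]$. Injectivity of
the Kodaira--Spencer map forces $[V_a,V_b]$ to project to zero in $T\cod$. Since
$H^0(\g_u)=0$, the $\g$-component of the lift vanishes too. These two statements
say that
\[
D_ae_b=D_be_a\ \text{ in }\C^m,\qquad D_aD_bF=D_bD_aF
\]
for any function $F$ of a third wave. Let $y_b$ be fibre coordinates for the
$b$th wave. The displayed identities are the cross derivative conditions for
\[
\del_aU=e_a(U,y_a),\qquad\del_ay_b=D_ay_b\quad(a\neq b).
\]
By Darboux's theorem, this system has a solution with $U(0)$ given and $y_b$
prescribed along the $b$th axis. By~\eqref{eq:secant}, its solutions are
reductions. Hence any $N$ simple waves with tangent tuple in $E^{(N)}$ are the
axes of a reduction, and $\qle$ is integrable.

\emph{The datum.} The operators $D_e$ just constructed are derivatives along
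reductions and satisfy~\eqref{eq:secant}, so they are those of~\eqref{eq:D}. At
$u=0$, the choice of principal parts gives $\Res_{p=q}\widehat{\xi(p)}=\xi(q)$.
Thus~\eqref{eq:res} returns the given bracket and the given $\delta$, and
Definition~\ref{d:datum}(4) ensures that the given $Y$ is recovered.

It remains to check~\eqref{eq:recover} for the given $\varpi$. It suffices to
take $\phi=\xi\otimes\ell$ with $\ell=\ell_\tau$. The integral
$\oint_\gamma\widehat{\xi(p)}$ has holomorphic values $v+\eta_\pm$ on $Y_\pm$,
and its jump across $\gamma$ is $\eta_+-\eta_--\zeta_v=\xi$. With
$\psi_\pm=\eta_\pm\otimes\ell$, it follows that
\[
(B_-\phi,B_+\phi,-\phi)=(\del_v\ell_-,\del_v\ell_+,\zeta_v\otimes\ell)
+(\delta\psi_-,\delta\psi_+,\psi_--\psi_+).
\]
This lies in $\ker\varpi$ by~\eqref{eq:var}, as $I=0$ at $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:class}]
Proposition~\ref{p:datum} assigns a datum to each equivalence class of regular
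integrable systems. The assignment is injective by Proposition~\ref{p:unique}
and surjective by Proposition~\ref{p:exist}. The description of the system
is~\eqref{eq:E}, together with Lemma~\ref{l:univ}.
\end{proof}

\begin{cor}
A regular system is integrable if and only if it satisfies~\eqref{eq:T}. Two
regular integrable systems whose coefficients have the same $1$-jet at $0$ are
equivalent.
\end{cor}
\begin{proof}
Propositions~\ref{p:datum} and~\ref{p:unique} use only~\eqref{eq:T}. By $(*)$,
the datum depends only on the $1$-jet of $\sigma$.
\end{proof}

Recall that a system is \emph{linearly degenerate} if $\del_e\kappa$ is tangent
to $X_u$ at $p$ for every wave $(p,e)$. By~\eqref{eq:tang}, this holds if and
only if $B$ has no double pole, that is, if and only if the anchor vanishes.

\begin{cor}
Consider a regular integrable system with $n=3$ and $k=m$, whose reduced
characteristic curves are smooth of degree $d$. If $d\geq4$, it is linearly
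degenerate. If $d\geq6$, it is equivalent to a system with constant
coefficients. The second statement fails for $d=5$.
\end{cor}
\begin{proof}
For $n=3$, Riemann--Roch and~\eqref{eq:E} give $k-m=h^1(\g\otimes L)$. Hence
$\g\otimes L$ has no cohomology, and is therefore semistable of slope
$\frac12\deg K$. So $\g$ is semistable of slope $\mu=\frac12d(d-5)$. A nonzero
anchor $\g\to K^{-1}$ requires $\mu\leq-d(d-3)$, that is, $d\leq3$.

If $d\geq6$, then $\mu>0$ and the anchor is zero. So $\delta$ and the bracket
are bundle maps $\g\to\cO$ and $\g\otimes\g\to\g$. Both vanish by comparison of
slopes, as $\g\otimes\g$ is semistable. Since $\varpi$ is unique, the datum is
that of the constant coefficient system with symbol $\sigma(0,\cdot)$.

On a smooth quintic, let $\g=P\oplus Q\oplus(P\otimes Q)$ with the Heisenberg
bracket, where $P,Q$ are general line bundles of degree zero, and let
$\delta=0$. Here $\deg L=\frac12\deg K$, so $\g\otimes L$ has no cohomology.
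This is a spectral datum with $k=m$ and nonzero bracket.
\end{proof}

\section{Twistor theory: the general solution}\label{s:tw}

By Theorem~\ref{t:class}, the system may be taken to be~\eqref{eq:E}.

\subsection{The Lax distribution}

Let $\uk\colon(\ft,0)\to(\cod,0)$ be a solution, and pull back the model family
by $\uk$. Let $\theta$ be the $L$-valued $1$-form $\tau\mapsto\ell_\tau$, and
$\cN\leq\ft\otimes\cO$ its kernel. A \emph{connection} on part of the family is
an $\cO$-linear lift $\nabla\colon\ft\otimes\cO\to\hg$. It is \emph{flat} if its
image is closed under brackets.

By Lemma~\ref{l:span}(1), one can write $d\uk=\sum_a\kappa_a\otimes e_a$, with
waves $e_a$ depending holomorphically on $t$. This defines a meromorphic
connection $\nabla_\tau=\sum_a\kappa_a(\tau)\hat e_a$. Its restriction
$\Lambda\colon\cN\to\hg$ is holomorphic, because $\kappa_a$ annihilates $\cN$ at
$p_a$. Call a connection \emph{adapted} if it restricts to $\Lambda$. Two
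adapted connections differ by $\eta\otimes\theta$, where $\eta$ is a section of
$\g\otimes L^{-1}$.

\begin{prop}\label{p:lax}
Every adapted connection satisfies
$\nabla_\tau\ell_{\tau'}=\nabla_{\tau'}\ell_\tau$, and $\Lambda(\cN)$ is closed
under brackets. Let $Z$ be one of $Y_+$, $Y_-$ and $\gamma$, and let $\ell_\tau$
be nowhere zero on $Z$. Then any lift of $\del_\tau$ near $Z$, over the line
$\C\tau$, extends uniquely to a flat adapted connection near $Z$.
\end{prop}
\begin{proof}
For the meromorphic connection, \eqref{eq:secant} gives
$\nabla_\tau\ell_{\tau'}=\sum_a\kappa_a(\tau)\kappa_a(\tau')B(e_a,\cdot)$, which
is symmetric. Adding $\eta\otimes\theta$ adds the symmetric term
$\delta(\eta\otimes\ell_\tau\otimes\ell_{\tau'})$.

This symmetry implies that brackets of sections of $\Lambda(\cN)$ are
annihilated by $\theta$. They thus lie in $\Lambda(\cN)\oplus\g$, and their
$\g$-components define a global section of $\g\otimes\bigwedge^2\cN^*$ on each
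curve. For a general three dimensional subspace $\ft'\leq\ft$, the bundle
$\cN'=\cN\cap(\ft'\otimes\cO)$ has $\bigwedge^2\cN'^*\cong L$. Since
$H^0(\g\otimes L)=0$, the section vanishes on every such $\cN'$, and so is zero.

Take coordinates with $\del_{t_1}=\del_\tau$, and put
$\Lambda_j=\Lambda(\del_{t_j}-(\ell_j/\ell_1)\del_{t_1})$ for $j\geq2$. The
brackets of these sections lie in $\Lambda(\cN)$ and annihilate
$t_2,\ldots,t_n$, so they vanish. The flows of the $\Lambda_j$ therefore extend
the given lift to a section $V$ commuting with them. The span of $V$ and the
$\Lambda_j$ is a flat adapted connection. Any flat adapted connection is
invariant under these flows, which proves uniqueness.
\end{proof}

\subsection{The Riemann--Hilbert problem}

In local coordinates, the differential equation in~\eqref{eq:RH} has the form
$\del_sM=a(z,M,s)M_z+b(z,M,s)$, with $a=O(M)$ and $b=O(M^2)$. Its
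characteristics define a flow on the total space of $L$ near $\gamma$, which
fixes the zero section and its normal bundle. The time one map $\Phi$ carries
the graph of $M_0$ to the graph of $M_1$.

Any family of solutions of this differential equation which vanishes at the base
point defines a gluing $\xi_s=h_s'(M_s)$. Differentiating the equation gives
$\del_s\del_vM_s=\cL_{\xi_s}\del_vM_s$. Together with~\eqref{eq:zeta}, this
shows that
\begin{equation}\label{eq:key}
\del_vM_s=g_s\,\del_vM_0,\qquad\zeta_v=\eta\otimes\del_vM_1,\quad\text{where}
\quad\eta=\int_0^1g_1g_s^{-1}h_s''(M_s)\,ds.
\end{equation}
Here $\eta$ is a section of $\g\otimes L^{-1}$ which does not depend on $v$.

\begin{proof}[Proof of Theorem~\ref{t:RH}]
\emph{The space of solutions of~\eqref{eq:RH}.} Let $\nu\colon\tilde Y\to Y$ be
the normalization. Choose an effective divisor $D$ over the interior of $Y_-$
such that $\tilde L=\nu^*L(D)$ has $H^1(\tilde L)=0$. Glue neighbourhoods of the
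zero section in the two pieces of $\tilde L$ by $\Phi$. The result is a smooth
surface containing $\tilde Y$ with normal bundle $\tilde L$. By Kodaira's
theorem~\cite{Kod}, the vanishing of $H^1(\tilde L)$ implies that the nearby
compact curves form a manifold $\tilde S$ with tangent space $H^0(\tilde L)$.
These curves are the solutions of~\eqref{eq:RH} in which $M_1$ is allowed to be
a section of $\tilde L$.

The true solutions form the zero set $S$ of the map
$P\colon\tilde S\to H^0(\nu_*\tilde L/L)$ given by the class of $M_1$. The
derivative $dP_0$ has kernel $H^0(L)$. Its image is the annihilator of
$H^0(\omega_Y\otimes L^{-1})$ under the residue pairing. But $P$ itself takes
values in this annihilator, because by~\eqref{eq:omega},
\[
\oint_\gamma\omega M_1=\oint_\gamma\omega M_0
+\oint_\gamma\omega\,\delta\!\int_0^1h_s(M_s)\,ds=0.
\]
So $S$ is a manifold with $T_0S=H^0(L)$. Define
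\[
t=\varpi\Bigl[M_1,\ M_0,\ \int_0^1h_s(M_s)\,ds\Bigr]\colon S\to H^0(L).
\]
By~\eqref{eq:key}, $\del_vM=(\del_vM_1,\del_vM_0)$ is a section of $L_g$, and
$\del_vt=\varpi_g(\del_vM)$. Hence $t$ is a coordinate system on $S$.

\emph{The solution $\uk$.} Pull back along $\ft\to H^0(L)$, so that
$\del_\tau M=\ell_\tau$. Let $\uk\colon\ft\to\cod$ be the map which
Lemma~\ref{l:univ} assigns to the gluing $h_s'(M_s)$. By~\eqref{eq:key}, the
Kodaira--Spencer class of $\del_\tau\uk$ is $[\eta\otimes\ell_\tau]$. Thus
$d\uk$ comes from the class $[\eta]\in H^1(\g_g\otimes L_g^{-1})$, and $\uk$
solves~\eqref{eq:E}.

\emph{Every solution arises.} Let $\uk$ be a solution with $\uk(0)=0$.
Proposition~\ref{p:lax}, applied to $\tau_\pm$, gives flat adapted connections
$\nabla^\pm$ near $Y_\pm$. Use them to trivialize the two pieces of the family.
Let $g(t)$ be the transition map, and $\zeta$ the $1$-form which relates the
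trivializations as in~\eqref{eq:lift}. In these trivializations $\theta$ is
closed. Hence $\theta=dM^\pm$ for sections $M^\pm(t)$ of $L$ over $Y_\pm$, with
$M^\pm(0)=0$ and $dM^-=g\,dM^+$.

Let $\tau=\tau_-$. On the line $t=y\tau$, and near $\gamma$, put
\[
\xi_s(y)=y\,\zeta_\tau(sy\tau),\qquad
M_s(y)=\int_0^yg(sx\tau)\,(\del_\tau M^+)(x\tau)\,dx.
\]
The gluing $\xi_s$ has flow $g(sy\tau)$, and its form~\eqref{eq:zeta} is
$\zeta_\tau(y\tau)\,dy$. Also $M_0=M^+$ and $M_1=M^-$ on this line. At $y=0$,
$\del_yM_s=\ell_\tau$ is nowhere zero, so $y\mapsto M_s(y)$ parametrizes the
fibres of $L$ near the zero section. There is therefore a unique $h_s$ with
\[
h_s(0)=0,\qquad h_s'(M_s(y))=\xi_s(y).
\]
It is a hamiltonian, since $\xi_s(0)=0$. The difference
$\del_sM_s-\delta(h_s(M_s))$ vanishes at $y=0$, and its $y$-derivative is
$\cL_{\xi_s}\del_yM_s-\delta(\xi_s\otimes\del_yM_s)=0$. So it is zero.

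Now, for every small $t$, solve $\del_sM_s=\delta(h_s(M_s))$ with $M_0=M^+(t)$.
Let $g^h(t)$ be the resulting gluing map. Composing the trivialization over
$Y_+$ with $g^h$ gives a flat connection near $\gamma$. By~\eqref{eq:key}, it
differs from $\nabla^+$ by a multiple of $dM^+=\theta$, so it is adapted. By
construction it agrees with $\nabla^-$ over the line $\C\tau$. By
Proposition~\ref{p:lax}, it equals $\nabla^-$.

Consequently $g^h=g$, the family defined by $h$ is isomorphic to the pullback of
the model family by $\uk$, and $dM_1=g\,dM^+=dM^-$. Thus $M_1=M^-$ extends to
$Y_-$, and $M_s(t)$ solves~\eqref{eq:RH}. By Lemma~\ref{l:univ}, the associated
map to $\cod$ is $\uk$, and $\varpi_g(\del_{\tau'}M)$ is the image of $\tau'$ in
$H^0(L)$ for every $\tau'\in\ft$. So the canonical coordinate of $M_s(t)$ is the
image of $t$, and $\uk$ is the solution defined by $h$.
\end{proof}

\end{document}
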